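\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\osc}{\mathrm{osc}\,}

\begin{document}

\title{Vanishing of the linear mobility for an elastic medium in a periodic
random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The random-phase sine-Gordon model describes a periodic elastic medium pinned by
impurities. It goes back to Fukuyama and Lee \cite{FL} and to Cardy and Ostlund
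\cite{CO}. In dimension three it is the standard scalar model for charge density
waves and for the Bragg glass phase of a vortex lattice \cite{GL}.

Let $d\ge3$, $L\ge3$, $\La=(\Z/L\Z)^d$ and $N=L^d$. Let $a=(a_x)_{x\in\La}$ be
independent uniform variables in $\R/\Z$, and let $V$ be a smooth function with
smallest period $1$, for instance $V(y)=g\cos 2\pi y$ with $g\neq0$. The energy
of $\phi\in\R^\La$ is
$$H(\phi)=\frac12\sum_{\{x,y\}}J_{xy}(\phi_x-\phi_y)^2+\sum_xV(\phi_x-a_x).$$
The couplings $J_{xy}\ge0$ are translation invariant and may depend on $L$. We
assume that $J_{xy}\ge J_0>0$ for neighbours and that $\sum_yJ_{xy}\le J_1$, with
$J_0,J_1$ fixed. In the \emph{nearest-neighbour model}, $J_{xy}=J_0$ for
neighbours and $J_{xy}=0$ otherwise. The inverse temperature is absorbed in $J$
and $V$, so every positive temperature and every disorder strength is allowed.

Under a uniform force $F$ the medium evolves according to
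$$d\phi_x=\big(F-\partial_xH(\phi)\big)\,dt+\sqrt2\,dW_x ,$$
where the $W_x$ are independent Brownian motions. Writing
$\bar\phi=N^{-1}\sum_x\phi_x$, the velocity and the \emph{linear mobility} are
$$v_L(F)=\lim_{t\to\infty}\frac{\bar\phi(t)}t,\qquad M_L=v_L'(0).$$
Both depend on $a$. Without the potential one would have $M_L=1$. For a vortex
lattice, $M_L$ is the linear resistivity of the sample in units of its
impurity-free value.

In the flux creep theory of Anderson and Kim \cite{AK} the pinning barriers are
bounded, and the mobility has a positive limit. M.~P.~A.~Fisher \cite{Fi},
Feigel'man, Geshkenbein, Larkin and Vinokur \cite{FGLV} and Nattermann \cite{Na}
predicted that the barriers diverge with the length scale, so that the linear
mobility vanishes at positive temperature. This is the property that would make
the glass a true superconductor. For the present model the predicted barriers
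grow like $L^{d-2}$ when $2<d<4$, and functional renormalisation supports this
\cite{GL,CGL}. The rigorous work that we know of concerns static quantities: the
absence of long-range order in the random-field XY model for $d\le4$ \cite{AW},
and bounds on height fluctuations \cite{GS,DEHP}. We know of no proof, at any
temperature, that $M_L$ tends to zero.

Our main result is that it does. For the nearest-neighbour model,
\begin{equation}\label{main}
\forall d\ge3,\ \forall J_0>0,\ \forall V,\qquad
M_L\xrightarrow[L\to\infty]{}0\quad\text{in probability.}
\end{equation}
When the couplings have a power tail we also obtain a rate. If
$J_{xy}\ge c|x-y|^{-d-\alpha}$ with $\alpha<d$, then for every $\ep>0$ there is
$\kappa>0$ such that, for large $L$,
\begin{equation}\label{rate}
\P\Big(M_L\le\exp\big(-\kappa L^{(d-\alpha)/2}\big)\Big)\ge1-\ep .
\end{equation}
The same bound holds for $v_L(F)$ when $0\le F\le\kappa L^{-(d+\alpha)/2}$. This
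covers $2<\alpha<d$, where the elasticity is of short-range type.

These results leave part of the physical picture open. The limit $F\to0$ is taken
before $L\to\infty$, and we do not prove the creep law for the infinite medium at
fixed force. We have no rate in \eqref{main}. For $d=3$ and $\alpha$ close to
$2$, the exponent in \eqref{rate} is about half of the predicted one.

The proofs are arranged in three sections.
\begin{itemize}
\item Section 2 bounds the mobility by the free energy difference between two
positions of the centre of mass. It then shows that this difference is large
whenever the mean profile is stable under a weak random force.
\item Section 3 derives the stability from the FKG inequality when all couplings
are positive, and proves \eqref{rate}.
\item Section 4 derives it for the nearest-neighbour model from the uniqueness of
an infinite cluster, and proves \eqref{main}.
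\end{itemize}

Throughout, $C$ and $c$ denote positive constants which depend only on
$d,J_0,J_1,V$ unless stated otherwise. We write $\|u\|=N^{-1}\sum_x|u_x|$, and
$\one$ is the constant vector equal to $1$.

\section{Preliminary: A criterion for pinning}

\subsection{Mobility and free energy}

Fix a parameter $\la\in[1,N^2]$. Define a symmetric matrix $Q$ and its inverse
$G$ by
$$\phi\cdot Q\phi=\sum_{\{x,y\}}J_{xy}(\phi_x-\phi_y)^2+\la\bar\phi^{\,2},
\qquad G=Q^{-1}.$$
Let $\nu_a$ be the probability measure on $\R^\La$ with density
$$\frac1{Z(a)}\exp\Big(-\frac12\phi\cdot Q\phi-\sum_xV(\phi_x-a_x)\Big).$$
We put $a^*=a+\frac12\one$ and
$$D=D(a)=\log Z(a)-\log Z(a^*).$$

The energy $H$ and the dynamics are defined on $\Omega=\R^\La/\Z\one$. There the
process is ergodic, since it is elliptic and $\phi-\bar\phi\one$ is an
Ornstein--Uhlenbeck process with an additional bounded drift. Let
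$\pi\propto e^{-H}$ be its invariant probability for $F=0$.

\begin{lem}\label{mob}
There is $w_*\in\{0,\frac12\}$ such that
\begin{equation}\label{neck}
\pi\Big(\mathrm{dist}(\bar\phi,w_*+\Z)\le\frac1{4\sqrt\la}\Big)\le Ce^{-|D|}.
\end{equation}
Moreover $M_L\le\min(1,C\la e^{-|D|})$.
\end{lem}

\begin{proof}
Let $q$ be the density on $\R/\Z$ of the sum of $\bar\phi$, taken under $\pi$,
and an independent centred Gaussian variable of variance $1/\la$. Translating
$\phi$ by $w\one$ shows that $q(w)$ is proportional to $Z(a-w\one)$. Hence
$q(0)/q(\frac12)=e^D$. Since $q\le C\sqrt\la$, one of the points
$w_*\in\{0,\frac12\}$ satisfies $q(w_*)\le C\sqrt\la\,e^{-|D|}$. On the other
hand $q(w_*)$ is at least $c\sqrt\la$ times the left side of \eqref{neck}. This
proves \eqref{neck}.

We now recall the classical variational formula for $M_L$ (see \cite{LR} for the
Einstein relation behind it). Put $\partial=\sum_x\partial_x$. The measure $\pi$
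is a bounded perturbation of the product of a Gaussian law and the uniform law on
a circle, so it satisfies a Poincar\'e inequality. The density $\rho_F$ of the
invariant law with respect to $\pi$ solves
$$\int\nabla\rho_F\cdot\nabla u\,d\pi=F\int\rho_F\,\partial u\,d\pi,
\qquad u\in H^1(\pi).$$
For small $F$ it is therefore given by a convergent series
$\rho_F=1+F\rho'+\cdots$ in $H^1(\pi)$, where
$\int\nabla\rho'\cdot\nabla u\,d\pi=\int\partial u\,d\pi$. Integration by parts
gives
$$v_L(F)=F-\frac1N\int\rho_F\,\partial H\,d\pi=F-\frac1N\int\partial\rho_F\,d\pi,$$
and so
$$M_L=1-\frac1N\int|\nabla\rho'|^2d\pi
=\min_{u\in H^1(\pi)}\frac1N\int|\one+\nabla u|^2d\pi .$$
The choice $u=0$ gives $M_L\le1$. Next let $k:\R\to\R$ have derivative
$2\sqrt\la$ within distance $1/(4\sqrt\la)$ of $w_*+\Z$, and derivative $0$
elsewhere. Then $k(w+1)=k(w)+1$, so $u=N(k(\bar\phi)-\bar\phi)$ is a function on
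$\Omega$. It gives $M_L\le\int k'(\bar\phi)^2d\pi\le C\la e^{-|D|}$.
\end{proof}

\subsection{Shifting the environment}

For $f\in\R^\La$ let $\nu_{a,f}$ be the probability measure proportional to
$e^{f\cdot\phi}\nu_a(d\phi)$. Let $m_a(f)\in\R^\La$ be its mean, and put
$m(a)=m_a(0)$. We set
$$\Psi_a(f)=\log\int e^{f\cdot\phi}d\nu_a,\qquad
\Psi^\circ_a(f)=\Psi_a(f)-f\cdot m(a)\ge0 .$$
The next lemma is the statistical tilt symmetry of \cite{SVBO}. The same argument,
a Gaussian shift followed by stationarity of the environment, was used by Mejane
\cite{Me} for directed polymers and by Dembin, Elboim, Hadas and Peled
\cite{DEHP} for minimal surfaces. Relative entropy is denoted by $\Ent$.

\begin{lem}\label{tilt}
The measure $\nu_{a,f}$ is the translate of $\nu_{a-Gf}$ by $Gf$, and
\begin{equation}\label{shift}
\Psi_a(f)=\tfrac12f\cdot Gf+\log Z(a-Gf)-\log Z(a).
\end{equation}
For deterministic $f$, the covariance matrix of $\nu_{a,f}$ has expectation $G$,
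and
\begin{equation}\label{means}
\E\Psi^\circ_a(f)=\E\,\Ent(\nu_{a,f}|\nu_a)=\tfrac12f\cdot Gf .
\end{equation}
\end{lem}

\begin{proof}
The first sentence follows from the change of variables $\phi\mapsto\phi+Gf$.
Since $a-Gf$ has the law of $a$, we get $\E\Psi_a(f)=\frac12f\cdot Gf$. The
function $\log Z$ is smooth on a compact torus, so we may differentiate under the
expectation. This gives $\E m_a(f)=Gf$ and the expected covariance. Finally
$\Ent(\nu_{a,f}|\nu_a)=f\cdot m_a(f)-\Psi_a(f)$.
\end{proof}

The eigenvalue of $Q$ on constants is $\la/N$. On the Fourier mode
$k\in(-\pi,\pi]^d\setminus\{0\}$ it is at least $c|k|^2$. Since $d\ge3$, it
follows that
\begin{equation}\label{green}
G_{xx}\le C,\qquad\E\Psi^\circ_a(\tau\one/N)=\frac{\tau^2}{2\la}\quad(\tau\in\R).
\end{equation}
We shall also use the following consequence of \eqref{shift}:
\begin{equation}\label{Dshift}
D(a-Gf)=D(a)+\Psi_a(f)-\Psi_{a^*}(f).
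\end{equation}

The gradient of \eqref{Dshift} at $f=0$ is $\delta(a)=m(a)-m(a^*)$. We show that
this vector is not small. In words, the medium changes its shape when it is moved
by half a period.

\begin{lem}\label{visible}
For every $\ep>0$ there is $c_\ep\in(0,1)$, independent of $L$ and $\la$, with
the following property. If $B\ge0$ and $\P(|D|\le B)\ge\ep$, then
$$\P\big(|D|\le B+1/c_\ep,\ \|\delta\|\ge c_\ep\big)\ge c_\ep .$$
\end{lem}

\begin{proof}
Constants with an index may depend on $\ep$. Fix $x\in\La$, and let $\hat a$ be
obtained from $a$ by adding $\frac12$ to the single coordinate $a_x$. Then
$|D(\hat a)-D(a)|\le C$. For $b\in\{a,\hat a\}$ put $b_t=b-tG\one_{\{x\}}$ and
$$g_b(t)=\Psi_b(t\one_{\{x\}})-\Psi_{b^*}(t\one_{\{x\}}).$$
By Lemma \ref{tilt},
$$D(b_t)=D(b)+g_b(t),\qquad\delta_x(b_t)=g_b'(t).$$

Let $A$ be the event that $|D(a)|\le B$ and that the four numbers
$\Psi^\circ_a(\pm2\one_{\{x\}})$, $\Psi^\circ_{a^*}(\pm2\one_{\{x\}})$ are at
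most $C_1$. By \eqref{means}, \eqref{green} and Markov's inequality, we can choose
$C_1$ so that $\P(A)\ge\ep/2$. Changing $a_x$ multiplies the density of $\nu_a$
by a factor bounded above and below. Hence, on $A$, the centred variable
$\phi_x-m_x(b)$ has exponential moments of orders $\pm2$ bounded by a constant
under each $\nu_b$, $b\in\{a,a^*,\hat a,\hat a^*\}$. In particular
$|g_b''|\le C_2$ on $[-1,1]$.

We claim that there is $c_1>0$ such that, on $A$,
\begin{equation}\label{claim}
\max_{b\in\{a,\hat a\}}\ \max_{|t|\le1}|g_b'(t)|\ge c_1 .
\end{equation}
Suppose not, and take a sequence of data $(L,J,\la,x,a)$, with $a\in A$, along
which the left side tends to $0$. Put $Y=\phi_x-a_x$, where the representative of
$a_x$ in $\R$ is chosen so that the mean of $Y$ under $\nu_a$ lies in $[0,1)$.
Let $P,P^*,\hat P,\hat P^*$ be the laws of this variable under
$\nu_a,\nu_{a^*},\nu_{\hat a},\nu_{\hat a^*}$. With
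$U(y)=V(y-\frac12)-V(y)$ we have
$$\hat P\propto e^{-U}P,\qquad\hat P^*\propto e^{U}P^* .$$
The integrals of $e^{2|y|}$ under these laws stay bounded. Along a subsequence,
the four laws therefore converge weakly and their Laplace transforms converge on
$[-1,1]$. Since $g_a\to0$, the laws $P$ and $P^*$ have the same limit $P_\infty$.
Since $g_{\hat a}\to0$, the measures $e^{-U}P_\infty$ and $e^UP_\infty$ are
proportional. Thus $U$ is constant $P_\infty$-almost everywhere.

Given the other coordinates, $Y$ has under $\nu_a$ a density proportional to
$\exp(-\frac12Q_{xx}(y-y_0)^2-V(y))$ for some $y_0$, and $Q_{xx}\le J_1+1$. So
the image of $P$ in $\R/\Z$ dominates $c$ times Lebesgue measure, and the same
holds for $P_\infty$. Hence $U$ is constant. As $U(y+\frac12)=-U(y)$, it vanishes
and $V$ has period $\frac12$. This contradiction proves \eqref{claim}.

Let $E_x=\{|D|\le B+C_3,\ |\delta_x|\ge c_2\}$, with $C_3$ large and
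$c_2=\min(1,c_1/2)$. On $A$, let $b$ attain the maximum in \eqref{claim}. If
$|g_b'(0)|\ge1$, then $b\in E_x$. Otherwise $|g_b|\le1+C_2$ on $[-1,1]$, and
$|g_b'|\ge c_1/2$ on a subinterval of length at least some $c_3\in(0,1)$. For $t$
in this subinterval, $b_t\in E_x$. In both cases
$$\sum_{b\in\{a,\hat a\}}\Big(\one_{E_x}(b)+\int_{-1}^1\one_{E_x}(b_t)\,dt\Big)
\ge c_3 .$$
Each $b_t$ has the law of $a$. Taking expectations gives
$\P(E_x)\ge c_4:=c_3\ep/12$.

This holds for every $x$. So with probability at least $c_4/2$, the event $E_x$
occurs for at least a fraction $c_4/2$ of the sites. In that case
$|D|\le B+C_3$ and $\|\delta\|\ge c_2c_4/2$.
\end{proof}

\subsection{An anti-concentration result}

Let $S\ge1$. From now on $f$ denotes a random force, independent of $a$, whose
coordinates are independent centred Gaussian variables of variance $S/N$. By
\eqref{means} and \eqref{green},
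\begin{equation}\label{entropy}
\E\,\Ent(\nu_{a,f}|\nu_a)\le CS .
\end{equation}
We measure the sensitivity of the mean profile to this force by
$$\Delta(S)=\E\min\big(1,\|m_a(f)-m(a)\|\big).$$

\begin{prop}\label{criterion}
For every $\ep>0$ there is $\eta\in(0,1)$, independent of $L$ and $\la$, such
that
$$S\ge1/\eta\ \text{ and }\ \Delta(S)\le\eta\quad\Longrightarrow\quad
\P\big(|D|\le\eta\sqrt S\big)\le\ep .$$
\end{prop}

\begin{proof}
As in Chatterjee's method for lower bounds on fluctuations \cite{Ch2}, we move $D$
by perturbations which are small in total variation. The direction of the
perturbation will depend on $a$, which is why we need the independent force $f$.

Suppose that $\P(|D|\le\eta\sqrt S)>\ep$. Put $c=c_\ep$, $B=\eta\sqrt S+1/c$ and
$$E=\{|D|\le B,\ \|\delta\|\ge c\}.$$
By Lemma \ref{visible}, $\P(E)\ge c$. Write $f=f'-f''$ with $f',f''$ independent
and identically distributed. The pair $(a,a-Gf)$ has the law of
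$(a-Gf'',a-Gf')$, whose two entries are independent and identically distributed
given $a$. Jensen's inequality yields
\begin{equation}\label{both}
\P(a\in E,\ a-Gf\in E)\ge c^2 .
\end{equation}

Now fix $a\in E$, and choose $e\in\{-1,1\}^\La$ with
$N^{-1}e\cdot\delta(a)=\|\delta(a)\|$. Let $k=\lceil2/c^2\rceil$, $t=5B/c$ and
$f_\tau=f+\tau e/N$. For $0\le\tau\le kt$, the conditional laws of $f_\tau$ and
$f$ given $a$ are at total variation distance at most $kt/\sqrt S$. By
\eqref{Dshift},
$$\frac d{d\tau}D(a-Gf_\tau)=\frac1Ne\cdot m_a(f_\tau)-\frac1Ne\cdot m_{a^*}(f_\tau).$$
The functions $e\cdot m_a(f_\tau)$ and $e\cdot m_{a^*}(f_\tau)$ are nondecreasing
in $\tau$, because $\Psi_a$ and $\Psi_{a^*}$ are convex.

Call a vector $u$ \emph{good} if $\|m_b(u)-m(b)\|\le c/4$ for $b=a$ and for
$b=a^*$. If $f_0$ and $f_{kt}$ are good, monotonicity shows that the derivative
above is at least $c/2$ on all of $[0,kt]$. As $ct/2>2B$, at most one
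$j\in\{1,\dots,k\}$ then satisfies $|D(a-Gf_{jt})|\le B$. Averaging over $j$, and
using the total variation bound twice, we obtain for $a\in E$
$$\P\big(|D(a-Gf)|\le B\,\big|\,a\big)\le
\frac1k+2\,\P(f\text{ is not good}\,|\,a)+\frac{2kt}{\sqrt S}.$$
By Markov's inequality, $\P(f\text{ is not good})\le8\Delta(S)/c$. Together with
\eqref{both} this gives
$$c^2\le\frac{c^2}2+\frac{16\eta}c+\frac{10k}c\Big(\eta+\frac{\sqrt\eta}c\Big),$$
which is false for $\eta$ small enough.
\end{proof}

\section{A first case: Positive couplings}

\begin{thm}\label{tails}
Let $\la=N^2\min_{x\ne y}J_{xy}$. For every $\ep>0$ there are $\kappa>0$ and
$C_\ep$, independent of $L$, such that with probability at least $1-\ep$,
$$M_L\le C_\ep e^{-\kappa\sqrt\la}\qquad\text{and}\qquad
\sup_{0\le F\le\kappa\sqrt\la/N}v_L(F)\le L^{C_\ep}e^{-\kappa\sqrt\la}.$$
\end{thm}

If $J_{xy}\ge c|x-y|^{-d-\alpha}$ then $\la\ge c'L^{d-\alpha}$, and \eqref{rate}
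follows. As another example, add the constant $N^{-2}L^{d-2-\gamma}$ to all
couplings of the nearest-neighbour model, with $0<\gamma<d-2$. This multiplies the
elastic energy of every configuration by only $1+O(L^{-\gamma})$, and the theorem
gives $M_L\le C_\ep\exp(-\kappa L^{(d-2-\gamma)/2})$.

\begin{proof}
Note that $\la\le2J_1N$. The statement is trivial for bounded $\la$, so we assume
that $\la$ is large. Then $1\le\la\le N^2$, and we use this value of $\la$ in
Section 2. The first step is the stability of the profile. Like Chatterjee's proof
of replica symmetry for the random field Ising model \cite{Ch1}, it combines the
FKG inequality with a bound on an averaged susceptibility.

\begin{prop}\label{stab1}
For every $S\ge1$ we have $\Delta(S)\le C\sqrt{S/\la}$.
\end{prop}

\begin{proof}
For $x\ne y$ we have $Q_{xy}=-J_{xy}+\la N^{-2}\le0$. So each $\nu_{a,u}$ has a
log-supermodular density, and all its covariances are nonnegative by the FKG
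inequality \cite{Pr}. The gradient $m_a(u)-m(a)$ of $\Psi^\circ_a$ therefore has
nonnegative coordinates when $u\ge0$, and nonpositive coordinates when $u\le0$.
It follows that
$$\Psi^\circ_a(\tau\one_A/N)\le\Psi^\circ_a(\tau\one/N)\qquad
\text{for all }A\subset\La,\ \tau\in\R .$$
The entropy inequality now gives
$$\frac\tau N\sum_{x\in A}\big(m_a(f)-m(a)\big)_x\le
\Ent(\nu_{a,f}|\nu_a)+\Psi^\circ_a(\tau\one/N).$$
Let $\tau>0$. Apply this to the set where $m_a(f)>m(a)$, apply it with $-\tau$ to
the complement, and add. By \eqref{green} and \eqref{entropy},
$$\tau\,\E\|m_a(f)-m(a)\|\le CS+\tau^2/\la .$$
It remains to take $\tau=\sqrt{S\la}$.
\end{proof}

Let $\eta$ be given by Proposition \ref{criterion}, and take $S=(\eta/C)^2\la$
with the constant $C$ of Proposition \ref{stab1}. We obtain
$\kappa=\kappa(\ep)\in(0,1)$ such that, for $\la$ large,
$$\P\big(|D|\ge4\kappa\sqrt\la\big)\ge1-\ep .$$
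Lemma \ref{mob} gives the bound on $M_L$. The bound on the velocity follows from
the next lemma.

\begin{lem}
For every $a$ and $0\le F\le1$ we have $v_L(F)\le L^Ce^{-(|D|-NF)/3}$.
\end{lem}

\begin{proof}
Put $\theta=e^{NF-|D|}$. Since $v_L(F)\le C$, we may assume that $\theta$ is
small. In this proof $a$ is fixed, and $E$ is the expectation over the dynamics.

On $\R^\La$ the semigroup $P_t$ of the driven process is symmetric with respect to
the infinite measure $\pi_F\propto e^{-H+NF\bar\phi}d\phi$. Let $I=[w_*-1,w_*)$,
and identify $\{\bar\phi\in I\}$ with $\Omega$. We normalise $\pi_F$ so that
$\pi\le\pi_F\le e^{NF}\pi$ on this set. Let
$$\chi(\phi)=\min\big(1,4\sqrt\la\,\mathrm{dist}(\bar\phi,\R\setminus I)\big).$$
From \eqref{neck} and $\la\le2J_1N$ we get
$$\int\chi\,d\pi_F\ge\frac12,\qquad\int\chi(1-\chi)\,d\pi_F\le C\theta,\qquad
\int|\nabla\chi|^2d\pi_F\le C\theta .$$
The spectral theorem gives
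$\int\chi(\chi-P_t\chi)\,d\pi_F\le t\int|\nabla\chi|^2d\pi_F$. Start $\phi$ from
the law proportional to $\chi\pi_F$, and let $t\ge1$. The probability that
$\bar\phi(t)\notin I$ is then at most $E[1-\chi(\phi(t))]\le Ct\theta$. The drift
of $\bar\phi$ is bounded, so by the Cauchy--Schwarz inequality
\begin{equation}\label{move}
E[\bar\phi(t)-\bar\phi(0)]\le1+Ct\sqrt{t\theta}.
\end{equation}

Let $\psi(0)$ have the invariant law of the driven process on $\Omega$. Lift it to
$\R^\La$ so that $\max_x(\psi_x(0)-\phi_x(0))\in(-1,0]$, and run $\psi$ and $\phi$
with the same Brownian motions. Since $J\ge0$, the order $\psi\le\phi$ is
preserved. With $\osc u=\max u-\min u$, this gives
$$t\,v_L(F)=E[\bar\psi(t)-\bar\psi(0)]\le
E[\bar\phi(t)-\bar\phi(0)]+1+E\,\osc\phi(0)+E\,\osc\psi(0).$$
Both expected oscillations are at most $L^C$. Indeed, the law of the mean-zero
part of $\phi(0)$ has density at most $e^{CN}$ with respect to the Gaussian law
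given by the elastic energy. The mean-zero part of $\psi$ is a stationary
Ornstein--Uhlenbeck process with rates at least $cL^{-2}$ and an additional drift
of norm at most $C\sqrt N$. By \eqref{move} we conclude that
$v_L(F)\le L^C/t+C\sqrt{t\theta}$, and we take $t=\theta^{-1/3}$.
\end{proof}

On the event $|D|\ge4\kappa\sqrt\la$, and for $NF\le\kappa\sqrt\la$, the lemma
gives $v_L(F)\le L^Ce^{-\kappa\sqrt\la}$. Theorem \ref{tails} is proved.
\end{proof}

\section{Extension to nearest-neighbour couplings}

For the nearest-neighbour model the term $\la\bar\phi^{\,2}$ destroys the FKG
property. The profile could then rise on one set and fall on another, with no
change in its centre of mass. We rule this out by a percolation argument.

\begin{thm}\label{nn}
For the nearest-neighbour model in dimension $d\ge3$, $M_L\to0$ in probability as
$L\to\infty$.
\end{thm}

\begin{proof}
The bound of Proposition \ref{stab1} survives in the following form.

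\begin{prop}\label{stab2}
For fixed $\la\ge1$ and $S\ge1$ we have
$\limsup_{L\to\infty}\Delta(S)\le C\sqrt{S/\la}$.
\end{prop}

\begin{proof}
Choose $e=e(a,f)\in\{-1,1\}^\La$ such that
$$X:=\|m_a(f)-m(a)\|=N^{-1}e\cdot\big(m_a(f)-m(a)\big).$$
We consider two laws for $(a,f,\phi,\phi')$. Under both, $\phi$ and $\phi'$ are
independent given $(a,f)$, and $\phi$ has law $\nu_a$. The field $\phi'$ has law
$\nu_a$ under $\P$, and law $\nu_{a,f}$ under $\P'$. Put $h=\phi'-\phi$.

\begin{lem}\label{ordered}
For every $\gamma>0$,
$$\P\big(N^{-1}e\cdot h>|\bar h|+\gamma\big)\xrightarrow[L\to\infty]{}0 .$$
\end{lem}

\begin{proof}
\emph{Step 1: the signs of $h$ form an Ising model.} This is a form of
Sheffield's cluster swapping \cite{Sh}. Put $s=\phi+\phi'$. Given $(a,f)$, the
density of $(s,h)$ under $\P$ is proportional to
$$\exp\Big(-\frac{s\cdot Qs+h\cdot Qh}4
-\sum_x\Big[V\Big(\frac{s_x+h_x}2-a_x\Big)+V\Big(\frac{s_x-h_x}2-a_x\Big)\Big]\Big).$$
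The bracket is even in $h_x$. Let $\cG$ be generated by $a$, $f$, $s$ and
$(|h_x|)_x$. Given $\cG$, the signs $\sigma_x$ of $h_x$ have weight
$$e^{-\la\bar h^2/4}\exp\Big(\sum_{xy}\beta_{xy}\sigma_x\sigma_y\Big),\qquad
\beta_{xy}=\tfrac12J_0|h_x||h_y|,$$
where the sum is over the edges of $\La$. Let $\P^0$ agree with $\P$ on $\cG$, the
signs being drawn without the first factor. Then
$d\P/d\P^0\le e^{\la\|h\|^2/4}$. By Lemma \ref{tilt},
$\E^0h_x^2=\E h_x^2=2G_{xx}\le C$. Hence, for every event $A$ and every $R>0$,
\begin{equation}\label{contig}
\P(A)\le C/R+e^{\la R/4}\,\P^0(A).
\end{equation}
The conditional density of $\phi_x$ given all other variables is bounded, so we
also have $\P^0(|h_x|\le u)\le Cu$ for $u>0$.

Under $\P^0$ we use the Edwards--Sokal coupling \cite{ES}. Given $\cG$, draw a
bond configuration $\omega$ from the random-cluster measure with $q=2$ and edge
parameters $1-e^{-2\beta_{xy}}$. Then give its clusters independent uniform signs.
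Given $\cG$ and all other bonds, the bond $xy$ is open with probability at least
$\tanh\beta_{xy}$. We write $\cC_x$ for the cluster of $x$, and
$\Gamma=\{x:|\cC_x|\ge\sqrt N\}$.

\emph{Step 2: small clusters.} Since $e$ is $\cG$-measurable, the independence of
the cluster signs and the Cauchy--Schwarz inequality give
\begin{equation}\label{small}
\E^0\Big(\frac1N\sum_{x\notin\Gamma}e_xh_x\Big)^2\le
\frac{\sqrt N}{N^2}\sum_x\E^0h_x^2\le\frac C{\sqrt N}.
\end{equation}

\emph{Step 3: large clusters.} Under $\P^0$ the law of $(h,\omega)$ is translation
invariant and its local marginals are tight. It suffices to prove the lemma along
a subsequence of any given subsequence. We may thus assume that $(h,\omega)$
converges locally in law to a stationary field on $\Z^d$, with law $\P^\infty$.
The following properties pass to the limit.
\begin{itemize}
\item $\E^\infty h_x^2\le C$, the variables $h_x$ are almost surely nonzero, and
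$h$ has constant sign on each cluster.
\item For each $x$ and $n$, the law is invariant under the map which changes the
sign of $h$ on $\cC_x$ when $|\cC_x|\le n$.
\item For every event $A$ depending on finitely many bonds other than $xy$,
$$\P^\infty(A,\ xy\text{ open})\ge\E^\infty[\one_A\tanh\beta_{xy}].$$
\end{itemize}
By the first and third properties, each bond is open with almost surely positive
conditional probability given the other bonds. A stationary bond percolation on
$\Z^d$ with this property has almost surely at most one infinite cluster. This is
the theorem of Burton and Keane \cite{BK}, in the form proved by Gandolfi, Keane
and Newman \cite{GKN}. Let $\cC_\infty$ be the infinite cluster, or the empty set
if there is none.

Let $\La_r=\{0,\dots,r-1\}^d$, and let $h^r_x$ be the average of $h$ over
$x+\La_r$. If $n\le\sqrt N$ and $r\le L$, translation invariance gives
$$\E^0\Big(\frac1N\sum_{x\in\Gamma}|h_x|-\|h^r\|\Big)_+\le
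\E^0\Big(\frac1{r^d}\sum_{x\in\La_r}|h_x|\one_{\{|\cC_x|\ge n\}}-|h^r_0|\Big)_+ .$$
The variable on the right is a continuous local function, bounded in $L^2$. We let
$L\to\infty$ and then $n\to\infty$. Since $h$ has a single sign on $\cC_\infty$,
the limit is
$$\E^\infty\Big(\Big|\frac1{r^d}\sum_{x\in\La_r\cap\cC_\infty}h_x\Big|-|h^r_0|\Big)_+
\le\E^\infty\Big|\frac1{r^d}\sum_{x\in\La_r\setminus\cC_\infty}h_x\Big| .$$
By the second property, the square of the last expectation is at most
$$\frac1{r^{2d}}\sum_{x,y\in\La_r}
\E^\infty\big[|h_xh_y|;\ y\in\cC_x,\ |\cC_x|<\infty\big].$$
The general term is at most
$C\,\E^\infty[h_0^2;\ |x-y|\le|\cC_0|<\infty]^{1/2}$, which tends to $0$ as
$|x-y|\to\infty$. So the average tends to $0$ as $r\to\infty$. Combining this with
\eqref{small}, and then using \eqref{contig}, we obtain
\begin{equation}\label{blocks}
\lim_{r\to\infty}\limsup_{L\to\infty}
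\P\big(N^{-1}e\cdot h>\|h^r\|+\gamma/2\big)=0 .
\end{equation}

\emph{Step 4: block averages.} Let $\rho_r$ be the uniform probability on $\La_r$
and $\hat\rho_r$ its Fourier transform. By Lemma \ref{tilt}, the covariance of $h$
under $\P$ is $2G$. Therefore
$$\limsup_{L\to\infty}\E(h^r_0-\bar h)^2\le
\limsup_{L\to\infty}\frac CN\sum_{k\ne0}\frac{|\hat\rho_r(k)|^2}{|k|^2}
\le C\int_{[-\pi,\pi]^d}\frac{|\hat\rho_r(k)|^2}{|k|^2}\,dk .$$
As $d\ge3$, this tends to $0$ when $r\to\infty$, by dominated convergence. Since
$\|h^r\|\le|\bar h|+\|h^r-\bar h\one\|$, the lemma follows from \eqref{blocks}.
\end{proof}

Let $A$ be the event in Lemma \ref{ordered}. By \eqref{entropy} we have
$\Ent(\P'|\P)\le CS$, and so
$$\P'(A)\le\frac{CS+\log2}{\log(1/\P(A))}\xrightarrow[L\to\infty]{}0 .$$
Write $N^{-1}e\cdot h=X+Y$. Under $\P'$ the variable $Y$ is centred given $(a,f)$,
and $\E'Y^2\le2G_{00}\le C$ by Lemma \ref{tilt}. Outside $A$ we have
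$X+Y\le|\bar h|+\gamma$. Hence
$$\min(1,X)\le\one_A+(|\bar h|+\gamma-Y)\one_{A^c}.$$
Since $\E'[Y\one_{A^c}]=-\E'[Y\one_A]$, this gives
$$\Delta(S)\le\E'|\bar h|+\gamma+\P'(A)+C\sqrt{\P'(A)} .$$

It remains to bound $\E'|\bar h|$. Let $\bar m$ be the spatial average of $m(a)$.
For $\tau>0$ the entropy inequality gives
$$\tau\int|\bar\phi-\bar m|\,d\nu_{a,f}\le\Ent(\nu_{a,f}|\nu_a)+\log2
+\Psi^\circ_a(\tau\one/N)+\Psi^\circ_a(-\tau\one/N),$$
and the same holds with $0$ in place of $f$. Take $\tau=\sqrt{S\la}$. By
\eqref{green} and \eqref{entropy} we get $\E'|\bar h|\le C\sqrt{S/\la}$. As
$\gamma$ is arbitrary, Proposition \ref{stab2} follows.
\end{proof}

Fix $\ep>0$, and let $\eta$ be given by Proposition \ref{criterion}. For a fixed
large $\la$, take $S=(\eta/2C)^2\la$ with the constant $C$ of Proposition
\ref{stab2}. Then $S\ge1/\eta$, and $\Delta(S)\le\eta$ for all large $L$.
Proposition \ref{criterion} and Lemma \ref{mob} give $\kappa=\kappa(\ep)>0$,
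independent of $\la$, such that
$$\limsup_{L\to\infty}\P\big(M_L>C\la e^{-\kappa\sqrt\la}\big)\le\ep .$$
Letting $\la\to\infty$ and then $\ep\to0$ completes the proof of Theorem \ref{nn}.
\end{proof}

\end{document}
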